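# The moduli space of six unordered points in the plane is rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space of six unordered points in $\mathbb P^2$, which is birational to the moduli space of determinantal cubic surfaces, is rational over $\mathbb Q$. We also determine the ring of invariants of $4\times3\times3$ tensors. It has generators of degrees $12,24,24,36,48,108$ and one explicit relation.

## 1. Introduction

Let
$$\mathcal M=\big((\mathbb P^2)^6/\!/\mathrm{SL}_3\big)/\mathfrak S_6 .$$
This fourfold is birational to the moduli space of cubic surfaces with a determinantal representation, a cover of degree 72 of the moduli space of cubic surfaces. A determinantal representation is a tensor in
$$T=U^\vee\otimes V^\vee\otimes W^\vee,\qquad \dim U=4,\quad \dim V=\dim W=3 .$$
So over $\mathbb C$, the space $\mathcal M$ is birational to $\mathbb P(T)/\!/G$, where $G=\mathrm{SL}(U)\times \mathrm{SL}(V)\times \mathrm{SL}(W)$.

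### Previous results

By work of Coble [C] (see [DO]), $\mathcal M$ is a double cover of $\mathbb P(2,3,4,5,6)$. The base of this cover, the moduli space of double-sixes, is therefore rational. The rationality of $\mathcal M$ itself has remained open; the problem is recorded, for example, by Takagi and Zucconi [TZ].

Bauer and Verra [BV] proved that the moduli space $\mathcal R_{4,3}$ of genus four curves with a point of order three in the Jacobian is birational to $\mathcal M\times\mathbb P^5$. Using the rationality of the space of double-sixes, with a proof due to Dolgachev, they deduced that the quotient of $\mathcal R_{4,3}$ by $\eta\mapsto\eta^{-1}$ is rational.

On the tensor side, the invariants of $3\times3\times3$ tensors form a polynomial ring with generators of degrees $6,9,12$ (Vinberg; see [BH]). For $4\times3\times3$ tensors, Sherratt [S] recently determined the stable and semistable loci. That paper describes $\mathbb C[T]^G$ only up to finite extension. It uses the invariants of the cubic surface and an invariant $R_{24}$ of degree 24, which vanishes exactly when $\varphi(u,\cdot,\cdot)$ has rank at most one for some $u\neq0$.

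### New results

**Theorem A.** *The variety $\mathcal M$ is rational over $\mathbb Q$, and hence over every field of characteristic zero.*

Theorem 3.3 gives four explicit generators of the function field.

**Theorem B.** *The ring $\mathbb C[T]^G$ is minimally generated by six invariants $I_{12},I_{24},I'_{24},I_{36},I_{48},I_{108}$ of the indicated degrees. The ideal of relations is generated by*
$$I_{108}^2=\frac{1}{I_{48}^{3}}\operatorname{Disc}_t\Big((t^3+I_{24}t+I_{36})^2-I_{48}\,(t^2+I_{12}t+I'_{24})\Big),\tag{1}$$
*whose right side is a polynomial. Thus $\mathbb P(T)/\!/G$ is a hypersurface of degree $18$ in $\mathbb P(1,2,2,3,4,9)$. Up to nonzero scalars, $I_{48}$ is the hyperdeterminant and $R_{24}=I_{12}^2-4I'_{24}$.*

**Corollary C.**

1. *The quotient $\mathbb P(T)/\!/G$ is rational, and $\mathbb C(T)^G$ is purely transcendental over $\mathbb C$.*
2. *The moduli space $\mathcal R_{4,3}$ is rational over $\mathbb C$.*
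3. *The invariant ring of $5\times3\times3$ tensors has the same presentation, with generators of degrees $15,30,30,45,60,135$.*
4. *The Kronecker coefficients $g_k=g\big((3k,3k,3k,3k),(4k,4k,4k),(4k,4k,4k)\big)$ satisfy*
$$\sum_{k\ge0}g_kq^k=\frac{1+q^9}{(1-q)(1-q^2)^2(1-q^3)(1-q^4)} .$$

### Method and credit

Coble's double cover has equation $y^2=\kappa\,c\operatorname{Disc}(f)$. Here $f$ is a sextic polynomial, $c$ is the Igusa quartic in its roots, and $\kappa$ is a constant. We regard the roots as positions of six Calogero–Moser particles at rest, and then exchange the roles of the two Calogero–Moser matrices. In the new coordinates, $\operatorname{Disc}(f)$ becomes a single coordinate up to squares. The key fact is that $c$ drops from degree four to degree two in the momenta.

The matrix description of the Calogero–Moser system is due to Kazhdan, Kostant and Sternberg [KKS], and the exchange is Wilson's bispectral involution [W]. The skew matrix $(1/(x_i-x_j))$ also appears in Mestre's work on polynomials with square discriminant [M].

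Noether's problem for alternating groups, which concerns the cover $y^2=\operatorname{Disc}(f)$, was recently solved in [N]. That result encouraged the present approach. I have not seen its proof, which may contain a version of Lemma 3.1, and I claim no priority for that lemma. Our cover is different because of the factor $c$, and we do not use [N]. We also do not use the stability classification of [S].

## 2. Coble's ring

In Sections 2 and 3 we work over $\mathbb Q$. Let $M_n$ be the space of $\mathrm{SL}_3$-invariant polynomials in six vectors $v_1,\dots,v_6\in\mathbb A^3$ that have degree $n$ in each vector. Put $M=\bigoplus M_n$, so that $\mathcal M=\operatorname{Proj}M^{\mathfrak S_6}$. Brackets $[ijk]=[v_iv_jv_k]$ denote determinants.

Let $Q\in M_2$ be the $6\times6$ determinant that vanishes when the six points lie on a conic. Permutations act on $Q$ by the sign character.

**Coble's theorem** ([C], [DO], [HMSV, §2]). *There are $x_1,\dots,x_6\in M_1$, permuted by $\mathfrak S_6$ through an outer automorphism, such that $M$ is generated by the $x_i$ and $Q$. The defining relations are*
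$$\sum x_i=0,\qquad Q^2=\kappa c,\qquad\text{where}\quad 16c=4\sum x_i^4-\Big(\sum x_i^2\Big)^2\tag{2}$$
*and $\kappa$ is a nonzero constant.*

The $x_i$ can be chosen over $\mathbb Q$, because two rational representations of a finite group that are isomorphic over $\mathbb C$ are isomorphic over $\mathbb Q$. Then $\kappa\in\mathbb Q^\times$.

Write, uniquely,
$$f(t)=\prod_{i=1}^6(t-x_i)=A(t)^2-B(t),\qquad A=t^3+at+b,\quad B=ct^2+dt+e .\tag{3}$$
By Newton's identities, this $c$ agrees with the one in (2). The elements $a,b,c,d,e$ have degrees $2,3,4,5,6$. They are related to the coefficients of $f$ by a triangular substitution, so they freely generate the symmetric polynomials in the $x_i$.

An automorphism of $\mathfrak S_6$ preserves the sign character. Hence $y=Q\prod_{i<j}(x_i-x_j)$ is an invariant of degree 17, and
$$M^{\mathfrak S_6}=\mathbb Q[a,b,c,d,e]\oplus y\,\mathbb Q[a,b,c,d,e],\qquad y^2=\kappa\,c\operatorname{Disc}(f).\tag{4}$$

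## 3. Proof of Theorem A

Put $L_0=\mathbb Q(a,b,c,d,e)$ and $L=L_0(y)$. The function field $K=\mathbb Q(\mathcal M)$ consists of the elements of $L$ that are homogeneous of degree zero.

Define $6\times6$ matrices $X$ and $Y$ by
$$X=\operatorname{diag}(x_1,\dots,x_6),\qquad Y_{ij}=\frac1{x_i-x_j}\ \ (i\ne j),\qquad Y_{ii}=0 .$$
Then $X$ is symmetric, $Y$ is skew-symmetric, and $XY-YX+\mathrm{Id}$ is the matrix with all entries equal to 1. Define $h_1,h_2,h_3,m_1,m_2,\psi$ by
$$\det(s\,\mathrm{Id}-Y)=s^6+h_1s^4+h_2s^2+h_3,$$
$$m_1=\operatorname{tr}(XY^2),\qquad m_2=\operatorname{tr}(XY^4),\qquad \psi=Q\operatorname{Pf}(Y).$$
Permuting the $x_i$ conjugates $X$ and $Y$ by the same permutation matrix. Hence the $h_j$ and $m_j$ lie in $L_0$, and $\operatorname{Pf}(Y)$ is alternating. The degrees are
$$\deg h_j=-2j,\qquad \deg m_1=-1,\qquad \deg m_2=-3,\qquad \deg\psi=-1 .$$

**Lemma 3.1.** *We have $L_0=\mathbb Q(h_1,h_2,h_3,m_1,m_2)$. In particular, these five elements are algebraically independent.*

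*Proof.* We first check that $Y$ has distinct eigenvalues. Specialize $x$ to $(0,1,N,N+2,2N,2N+3)$, translated so that its sum is zero. As $N\to\infty$, the matrix $Y$ tends to a block diagonal matrix with eigenvalues $\pm\sqrt{-1}$, $\pm\sqrt{-1}/2$, $\pm\sqrt{-1}/3$.

So, over an algebraic closure of $L$, the matrix $Y$ has six distinct eigenvalues $\lambda_i$. We index them by $i\in\{\pm1,\pm2,\pm3\}$ so that $\lambda_{-i}=-\lambda_i$.

In an eigenbasis of $Y$, the rank one matrix $XY-YX+\mathrm{Id}$ has all diagonal entries equal to 1. After rescaling the basis vectors, all its entries equal 1. In this basis $X$ becomes
$$P+Z,\qquad P=\operatorname{diag}(p_i),\qquad Z_{ij}=\frac1{\lambda_j-\lambda_i}\ \ (i\neq j),\qquad Z_{ii}=0 .\tag{5}$$

Transposing in the original basis shows that $\operatorname{tr}(XY^n)=0$ for odd $n$. Thus
$$\sum_{i=1}^3(p_i-p_{-i})\lambda_i^n=0\qquad(n=1,3,5).$$
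The elements $\lambda_1^2,\lambda_2^2,\lambda_3^2$ are distinct and nonzero, so $p_{-i}=p_i$. The traces for $n=0,2,4$ then give
$$\sum_{i=1}^3p_i=0,\qquad 2\sum_{i=1}^3\lambda_i^2p_i=m_1,\qquad 2\sum_{i=1}^3\lambda_i^4p_i=m_2 .\tag{6}$$

Solve this Vandermonde system for the $p_i$ and substitute into $f(t)=\det(t\,\mathrm{Id}-P-Z)$. This expresses each coefficient of $f$ as a polynomial in $m_1,m_2$. The coefficients of these polynomials are universal rational functions of $\lambda_1,\lambda_2,\lambda_3$ over $\mathbb Q$, with denominators dividing a power of $\prod_{i\ne j}(\lambda_i-\lambda_j)$.

A signed permutation of $\lambda_1,\lambda_2,\lambda_3$, with $m_1,m_2$ held fixed, conjugates $P+Z$ by a permutation matrix. The rational functions are therefore symmetric in $\lambda_1^2,\lambda_2^2,\lambda_3^2$, so they are rational functions of $h_1,h_2,h_3$.

The coefficients of $f$ generate $L_0$, which proves the equality of fields. Algebraic independence follows because $L_0$ has transcendence degree five. ∎

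**Lemma 3.2.** *There are $q_0,q_{11},q_{12},q_{22}\in\mathbb Q(h_1,h_2,h_3)$, with $q_0\ne0$, such that*
$$c=q_0+q_{11}m_1^2+q_{12}m_1m_2+q_{22}m_2^2 .$$

*Proof.* By (2) and (5),
$$16c=4\operatorname{tr}\big((P+Z)^4\big)-\Big(\operatorname{tr}\big((P+Z)^2\big)\Big)^2 .$$
The right side is homogeneous of degree four in $(P,Z)$. By transposition, it is unchanged when $Z$ is replaced by $-Z$. It therefore has only terms of degrees $0$, $2$ and $4$ in $P$.

Since $p_{-i}=p_i$, the term of degree four is
$$8(p_1^4+p_2^4+p_3^4)-4(p_1^2+p_2^2+p_3^2)^2 .$$
This vanishes because $p_1+p_2+p_3=0$. By (6), the $p_i$ are linear forms in $m_1,m_2$. So $c$ has the stated shape, and its coefficients lie in $\mathbb Q(h_1,h_2,h_3)$ by the symmetry used in Lemma 3.1.

It remains to show that $16q_0=4\operatorname{tr}(Z^4)-(\operatorname{tr}Z^2)^2$ is nonzero. By Lemma 3.1, we may treat $\lambda_1,\lambda_2,\lambda_3$ as independent variables. Fix general $\lambda_2,\lambda_3$ and let $\lambda_1\to0$. Then $2\lambda_1Z$ tends to a matrix whose only nonzero block is $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Hence $(2\lambda_1)^4\cdot16q_0$ tends to $4\cdot2-(-2)^2=4$. ∎

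**Theorem 3.3.** *The field $\mathbb Q(\mathcal M)$ is generated by the four algebraically independent functions*
$$\tau_1=\frac{h_2}{h_1^2},\qquad \tau_2=\frac{h_3}{h_1^3},\qquad \tau_3=\frac{m_1}{\psi},\qquad \tau_4=\frac{m_2}{h_1\psi}.$$

*Proof.* We have $\operatorname{Pf}(Y)^2=h_3\ne0$. So $\psi/y=\operatorname{Pf}(Y)/\prod_{i<j}(x_i-x_j)$ is a nonzero element of $L_0$. Therefore
$$L=\mathbb Q(h_1,h_2,h_3,m_1,m_2,\psi),\qquad \psi^2=\kappa h_3c .\tag{7}$$

The functions $\tau_i$ have degree zero, so $K'=\mathbb Q(\tau_1,\dots,\tau_4)$ is contained in $K$. The expression in Lemma 3.2 is unique, by algebraic independence. Hence $q_0,q_{11},q_{12},q_{22}$ are homogeneous of degrees $4,6,8,10$. Put
$$r_0=\kappa h_3q_0/h_1,\qquad r_{11}=\kappa h_3q_{11},\qquad r_{12}=\kappa h_1h_3q_{12},\qquad r_{22}=\kappa h_1^2h_3q_{22}.$$
These are elements of degree zero in $\mathbb Q(h_1,h_2,h_3)$, so they lie in $\mathbb Q(\tau_1,\tau_2)$. Dividing the relation in (7) by $\psi^2$ gives
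$$1=r_0\,\frac{h_1}{\psi^2}+r_{11}\tau_3^2+r_{12}\tau_3\tau_4+r_{22}\tau_4^2 .$$
Since $r_0\neq0$, it follows that $h_1/\psi^2\in K'$. Thus $K'(\psi)$ contains $h_1$, and then also $h_2,h_3,m_1,m_2$. So $L=K'(\psi)$.

We now have $K'\subseteq K\subseteq K'(\psi)$. The element $\psi$ is transcendental over $K$, because it is homogeneous of nonzero degree. If $K$ were larger than $K'$, then $\psi$ would be algebraic over $K$. Hence $K=K'$. Since $K$ has transcendence degree four, the $\tau_i$ are algebraically independent. ∎

This proves Theorem A.

## 4. From tensors to six vectors

From now on we work over $\mathbb C$. We extend scalars in $M$ and rescale $y$ so that $y^2=c\operatorname{Disc}(f)$. Fix volume forms on $U$, $V$ and $W$.

A general tensor $\varphi\in T$ is a surjection $V\otimes W\to U^\vee$, with a five-dimensional kernel $\Lambda$. Let $\Gamma\subset\bigwedge^5(V\otimes W)$ be the affine cone over $\operatorname{Gr}(5,V\otimes W)$. It is a normal variety. The first fundamental theorem for $\mathrm{SL}(U)$ gives
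$$S:=\mathbb C[T]^G=\mathbb C[\Gamma]^{\mathrm{SL}(V)\times \mathrm{SL}(W)},\tag{8}$$
where the Plücker coordinates have degree four in $\varphi$.

The centre of $\mathrm{SL}(V)$ forces the Plücker degree of an invariant to be divisible by three. Let $S_k$ be the space of invariants of Plücker degree $3k$, that is, of degree $12k$ in $\varphi$. For $J\in S_k$ and $g\in \mathrm{GL}(W)$ we have $J(g\omega)=\det(g)^{5k}J(\omega)$.

### The comparison map

A *Gale pair* is a pair $(v,w)\in V^6\times W^6$ such that the $v_i$ span $V$, the $w_i$ span $W$, and $\sum v_i\otimes w_i=0$. Equivalently, the $3\times6$ matrices $v$ and $w$ have row spaces that are orthogonal complements in $\mathbb C^6$. Every spanning $v$ has a partner $w$. The partner is unique up to $\mathrm{GL}(W)$, and locally it can be chosen to depend regularly on $v$.

Complementary minors of orthogonal complements are proportional. So there is a unique $\rho=\rho(v,w)\ne0$ with
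$$[v_{\sigma1}v_{\sigma2}v_{\sigma3}]=\operatorname{sgn}(\sigma)\,\rho\,[w_{\sigma4}w_{\sigma5}w_{\sigma6}]\qquad\text{for all }\sigma\in\mathfrak S_6 .$$
Put
$$\omega(v,w)=(v_2\otimes w_2)\wedge\dots\wedge(v_6\otimes w_6)\in\Gamma .$$
These quantities transform as follows.

* **(i)** Replacing $w$ by $gw$ replaces $\omega$ by $g\omega$ and $\rho$ by $\rho/\det g$.
* **(ii)** Replacing one pair $(v_i,w_i)$ by $(sv_i,s^{-1}w_i)$ fixes $\omega$ and multiplies $\rho$ by $s$.
* **(iii)** Permuting the six pairs multiplies both $\omega$ and $\rho$ by the sign of the permutation. For $\omega$ this uses $\sum v_i\otimes w_i=0$.

For $J\in S_k$, define
$$\Phi(J)(v)=\rho(v,w)^{5k}\,J(\omega(v,w)).$$
By (i), this is independent of $w$. It is regular on the set of spanning sextuples, whose complement in $V^6$ has codimension four, so it is a polynomial. It is $\mathrm{SL}(V)$-invariant, and by (ii) and (iii) it lies in $M_{5k}^{\mathfrak S_6}$. We obtain a ring homomorphism $\Phi:S\to M^{\mathfrak S_6}$.

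For a polynomial $F$ on $V^6$, let $\nu(F)$ be its order of vanishing along the linear subspace $\{v_1=v_2\}$.

**Proposition 4.1.** *The map $\Phi$ restricts to an isomorphism*
$$S_k\ \xrightarrow{\ \sim\ }\ \{F\in M_{5k}^{\mathfrak S_6}:\nu(F)\ge2k\}.$$

*Proof.* **Step 1: $\nu(\Phi(J))\ge2k$.** Take general vectors $(v_1,u,v_3,\dots,v_6)$, with partner $(w_1,\dots,w_6)$ and ratio $\rho_0$. For $\epsilon\ne0$, the sextuples
$$(v_1,\ v_1+\epsilon u,\ v_3,\dots,v_6),\qquad (w_1-\epsilon^{-1}w_2,\ \epsilon^{-1}w_2,\ w_3,\dots,w_6)$$
form a Gale pair. For this pair $\rho=\epsilon\rho_0$, and $\epsilon\omega$ is polynomial in $\epsilon$. So the value of $\Phi(J)$ is divisible by $\epsilon^{5k-3k}$.

**Step 2: transverse subspaces.** Let $\Sigma=\mathbb PV\times\mathbb PW\subset\mathbb P^8$ be the Segre fourfold. It has degree six and canonical bundle $\mathcal O(-3)$, and it is arithmetically Cohen–Macaulay. A $\mathbb P^5$ transverse to $\Sigma$ therefore cuts out an elliptic normal sextic $E$. By Riemann–Roch,
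$$\text{every effective divisor of degree five on $E$ spans a $\mathbb P^4$.}\tag{9}$$

Call $\Lambda\in\operatorname{Gr}(5,V\otimes W)$ *transverse* if $\mathbb P\Lambda$ meets $\Sigma$ transversally, necessarily in six points. By Bertini's theorem, such a $\mathbb P\Lambda$ lies in a transverse $\mathbb P^5$. By (9), any five of the six points span $\mathbb P\Lambda$. The points therefore have representatives $v_i\otimes w_i$ with sum zero.

The $v_i$ span $V$. Otherwise $\Lambda\subset V'\otimes W$ with $\dim V'=2$, and $\mathbb P\Lambda$ would meet the threefold $\mathbb PV'\times\mathbb PW$ in positive dimension. Likewise the $w_i$ span $W$.

Thus $(v,w)$ is a Gale pair, and $\omega(v,w)$ is a nonzero Plücker vector of $\Lambda$. Since transverse subspaces are dense, $\Phi$ is injective.

The pair $(v,w)$ is determined by $\Lambda$ up to the operations (ii) and (iii) and a common rescaling of the $w_i$. For any $F\in M_{5k}^{\mathfrak S_6}$, the rules (i)–(iii) show that
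$$J_F\big(s\,\omega(v,w)\big)=s^{3k}\rho(v,w)^{-5k}F(v)\qquad(s\in\mathbb C^\times)\tag{10}$$
is a well-defined invariant function on the part of $\Gamma\setminus\{0\}$ over the transverse locus. It is regular there, because the choices can be made étale locally. If $J_F$ extends to $\Gamma$, then $\Phi(J_F)=F$, since this equality holds on a nonempty open subset of $V^6$.

It remains to show that $J_F$ extends when $\nu(F)\ge2k$.

**Step 3: the non-transverse locus.** Let $\mathcal D$ be the set of non-transverse $\Lambda$. It consists of the $\Lambda$ such that $\mathbb P\Lambda$ contains a tangent line of $\Sigma$. So it is the image of a Grassmann bundle over the projectivized tangent bundle of $\Sigma$, and it is irreducible.

The members of $\mathcal D$ that lie in a transverse $\mathbb P^5$ form a nonempty open subset of $\mathcal D$. Hence $\mathcal D$ is dominated by the irreducible family of data $(E;P,P_3,\dots,P_6)$, where $E$ is as in Step 2 and $2P+P_3+\dots+P_6$ is a hyperplane section of $E$.

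Take a general member of this family. The five points are distinct, and each of $(P,P_3,P_4)$ and $(P,P_5,P_6)$ is a general triple on $E$. Neither projection of $E$ lies in a line, since otherwise the span of $E$ would meet $\Sigma$ in a threefold. So both triples have non-collinear images in $\mathbb PV$ and in $\mathbb PW$.

Using a uniformization of $E$, put $P_1=P-\epsilon$ and $P_2=P+\epsilon$. Then $P_1+\dots+P_6$ is a hyperplane section of $E$. It spans a subspace $\Lambda_\epsilon$, which is transverse for small $\epsilon\ne0$.

Choose representatives $z_i=v_i\otimes w_i$ of the $P_i$. For $i\geq3$ take them constant. For $i=1,2$ take them from a single holomorphic lift of $E$ to $V\times W$ near $P$. Then $v_1-v_2=O(\epsilon)$. By (9), the Plücker vector $\omega_\epsilon=z_2\wedge\dots\wedge z_6$ of $\Lambda_\epsilon$ is nonzero at $\epsilon=0$. We may therefore write
$$\frac{z_2-z_1}{\epsilon}=\sum_{i=2}^6\mu_i(\epsilon)z_i$$
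with holomorphic $\mu_i$. For $i\ge3$ we have $\mu_i(0)\ne0$, by (9) applied to $2P+P_3+\dots+P_6-P_i$.

Put $\ell_1=1$, $\ell_2=\epsilon\mu_2-1$, and $\ell_i=\epsilon\mu_i$ for $i\ge3$. Then $\sum\ell_iz_i=0$, so $(v_i,\ell_iw_i)_i$ is a Gale pair for $\Lambda_\epsilon$ when $\epsilon\neq0$ is small. Write $\sim$ for equality up to a holomorphic unit at $\epsilon=0$. For this pair,
$$\omega=\ell_2\cdots\ell_6\,\omega_\epsilon\sim\epsilon^4\omega_\epsilon,\qquad 
\rho=\pm\frac{[v_1v_3v_4]}{\ell_2\ell_5\ell_6\,[w_2w_5w_6]}\sim\epsilon^{-2}.$$
By (10),
$$J_F(\omega_\epsilon)\sim\epsilon^{-12k}\epsilon^{10k}F(v)=O\big(\epsilon^{\nu(F)-2k}\big).\tag{11}$$

Suppose $\nu(F)\ge2k$. Then $J_F$ stays bounded along an arc approaching a general point of the cone over $\mathcal D$. So $J_F$ has no pole along that irreducible cone. Since $\Gamma$ is normal, $J_F$ is regular on $\Gamma$. ∎

## 5. Proof of Theorem B

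By (4), the monomials
$$a^\alpha b^\beta c^\gamma d^\delta e^\eta y^\iota,\qquad \alpha,\beta,\gamma,\delta,\eta\ge0,\quad\iota\in\{0,1\},\tag{12}$$
form a basis of $M^{\mathfrak S_6}$. We compute $\nu$ in this basis.

**Lemma 5.1.** *We have*
$$\nu(a)=\nu(b)=0,\qquad \nu(c)=\nu(d)=\nu(e)=2,\qquad \nu(y)=4 .$$
*The value of $\nu$ on a linear combination of the monomials (12) is the minimum of its values on the monomials that occur.*

*Proof.* Substitute $v_1=v+\epsilon u$ and $v_2=v-\epsilon u$, where $v$ and $u$ are variable vectors. Then $\nu$ is the order in $\epsilon$.

The transposition $(12)$ acts by $\epsilon\mapsto-\epsilon$. Through the outer automorphism, it permutes the $x_i$ as a product of three disjoint transpositions. The $x_i$ are bilinear in $v_1,v_2$, so they take the form
$$\xi_j\pm\epsilon\zeta_j+\epsilon^2\theta_j\quad(j=1,2,3),\qquad \xi_1+\xi_2+\xi_3=0 .$$

We claim that $\xi_1,\xi_2,\zeta_1,\zeta_2,\zeta_3$ are algebraically independent. It suffices to check this after specializing $v_3,v_4,v_5$ to the standard basis and $v_6$ to $(1,1,1)$. Write $v=(s_1,s_2,s_3)$.

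* The span of the $\zeta_j$ contains the coefficients of $\epsilon$ in $[123][456]$, $[124][356]$ and $[125][346]$. Up to nonzero constants, these are the three coordinates of $v\wedge u$.
* The span of the $\xi_j$ contains the constant terms of $[134][256]$ and $[135][246]$. Up to sign, these are $s_3(s_1-s_2)$ and $s_2(s_1-s_3)$.

Fix a general value of $v\wedge u$. Then $v$ can be any nonzero vector in the corresponding two-dimensional subspace. The two quadratic forms have no common nontrivial zero on this subspace, so they map it onto $\mathbb C^2$. This proves the claim.

Now
$$f(t)=\prod_{j=1}^3\big((t-\xi_j-\epsilon^2\theta_j)^2-\epsilon^2\zeta_j^2\big).$$
Comparing with (3) gives $A=A_0+O(\epsilon^2)$ and $B=\epsilon^2B_0+O(\epsilon^4)$, where
$$A_0=\prod_j(t-\xi_j)=t^3+a_0t+b_0,\qquad B_0=c_0t^2+d_0t+e_0 .$$
Evaluating $f=A^2-B$ at $t=\xi_j$ gives
$$B_0(\xi_j)=\zeta_j^2A_0'(\xi_j)^2 .$$
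So the $\xi_j$ and $\zeta_j$ are algebraic over $\mathbb C(a_0,b_0,c_0,d_0,e_0)$. By the claim, $a_0,\dots,e_0$ are algebraically independent. In particular they are nonzero, which gives the values of $\nu$ on $a,\dots,e$.

Next,
$$\operatorname{Disc}(f)=64\,\epsilon^6(\zeta_1\zeta_2\zeta_3)^2\operatorname{Disc}(A_0)^4+O(\epsilon^7).$$
Hence $y=\epsilon^4y_0+O(\epsilon^5)$, where
$$y_0^2=64\,c_0\operatorname{Disc}(A_0)^2\prod_jB_0(\xi_j).$$
The last product is a polynomial in $a_0,\dots,e_0$ containing the term $e_0^3$, so it is not divisible by $c_0$. Thus $c_0$ occurs in $y_0^2$ exactly once, and $y_0\notin\mathbb C(a_0,\dots,e_0)$.

The leading coefficients of the monomials (12) are therefore linearly independent over $\mathbb C$, and no cancellation can occur. ∎

### Generators

By Proposition 4.1 and Lemma 5.1, $\Phi(S_k)$ has a basis consisting of the monomials (12) with
$$2\alpha+3\beta+4\gamma+5\delta+6\eta+17\iota=5k,\qquad n:=\gamma+\delta+\eta+2\iota-k\ge0 .$$
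Eliminating $k$ gives
$$\gamma=2\alpha+3\beta+\eta+7\iota+5n .$$
So, as $k$ varies, these monomials are exactly the products
$$d^{\,\delta}\,(c^2a)^\alpha\,(ce)^\eta\,(c^3b)^\beta\,(c^5)^n\,(c^7y)^\iota,\qquad \alpha,\beta,\delta,\eta,n\geq 0,\quad\iota\in\{0,1\}.$$
Distinct exponents give distinct monomials. Define the six invariants by the following table.

| $J$ | $I_{12}$ | $I_{24}$ | $I'_{24}$ | $I_{36}$ | $I_{48}$ | $I_{108}$ |
|---|---|---|---|---|---|---|
| $\Phi(J)$ | $d$ | $c^2a$ | $ce$ | $c^3b$ | $c^5$ | $c^7y$ |
| $k$ | 1 | 2 | 2 | 3 | 4 | 9 |

The first five are algebraically independent and generate a polynomial ring $S'$, and
$$S=S'\oplus I_{108}S'.\tag{13}$$

### The relation

By (3),
$$c^6f(t/c)=(t^3+c^2a\,t+c^3b)^2-c^5(t^2+d\,t+ce).$$
This sextic has roots $cx_i$, so its discriminant is
$$c^{30}\operatorname{Disc}(f)=(c^5)^3(c^7y)^2 .$$
This proves (1). Since $\Phi(I_{108}^2)\in\mathbb C[a,b,c,d,e]$, equation (13) shows that $I_{108}^2\in S'$. So the right side of (1) is a polynomial.

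By (13), this relation generates all relations. It has degree 216, so none of the six generators is redundant.

### The hyperdeterminant

The hyperdeterminant of format $4\times3\times3$ is the irreducible equation of the hypersurface of degenerate tensors [GKZ, Ch. 14]. A tensor $\varphi$ is degenerate if there are nonzero $u,v,w$ with
$$\varphi(\cdot,v,w)=0,\qquad\varphi(u,\cdot,w)=0,\qquad\varphi(u,v,\cdot)=0 .$$
For such a tensor, either all Plücker coordinates vanish or $\mathbb P\Lambda$ fails to be transverse to $\Sigma$ at $v\otimes w$.

Since $\nu(c^5)=10>8$, equation (11) shows that $I_{48}$ vanishes on $\mathcal D$. So the hyperdeterminant divides $I_{48}$, and the quotient is an invariant. A member of a minimal homogeneous generating set is not a product of two invariants of positive degree. Hence the quotient is constant.

### The invariant $R_{24}$

Suppose that $[v_1v_2v_3]=0$ in a Gale pair. Then $[w_4w_5w_6]=0$, so some bilinear form of rank one vanishes on all six tensors $v_i\otimes w_i$. It follows that $\Phi(R_{24})(v)=0$.

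By symmetry, $\Phi(R_{24})\in M_{10}$ is divisible by all twenty brackets. Comparing degrees, it is a nonzero multiple of the product of the ten elements $[ijk][lmn]\in M_1$. These ten elements are pairwise non-proportional. Each is fixed by a Sylow 3-subgroup of $\mathfrak S_6$, so each is proportional to a sum of three of the $x_i$.

Where such a sum vanishes, $f=f_1f_2$ for two monic cubics with no $t^2$ term. Then $B=\big((f_1-f_2)/2\big)^2$, and so $d^2-4ce=0$. All ten linear forms therefore divide $d^2-4ce$, which has degree ten. Thus $\Phi(R_{24})$ is proportional to
$$d^2-4ce=\Phi(I_{12}^2-4I'_{24}).$$
This completes the proof of Theorem B. ∎

## 6. Proof of Corollary C

(1) Let $F\in M_{4j}^{\mathfrak S_6}$. Then $c^{4j}F$ has degree $20j$ and $\nu(c^{4j}F)\ge8j$, so it lies in $\Phi(S_{4j})$. Moreover $F/c^j=c^{4j}F/\Phi(I_{48})^j$. Hence $\Phi$ identifies the open sets
$$\{I_{48}\neq0\}\subset\mathbb P(T)/\!/G\qquad\text{and}\qquad\{c\ne0\}\subset\mathcal M_{\mathbb C}.$$
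By Theorem A, the quotient is rational. Since $G$ is connected and has no nontrivial characters, $\mathbb C(T)^G$ is the fraction field of $S$. This field is $\mathbb C(\mathcal M)(I_{12})$.

(2) By [BV], $\mathcal R_{4,3}$ is birational to $\mathcal M\times\mathbb P^4\times\mathbb P^1$. Now apply Theorem A.

(3) By the first fundamental theorem for $\mathrm{SL}_5$, the invariant ring of $\mathbb C^5\otimes V\otimes W$ is also the right side of (8). The Plücker coordinates now have degree five.

(4) By Schur–Weyl duality, $g_k=\dim S_k$. The formula follows from (13). ∎
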